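\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Her}{\mathrm{Her}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Oinf}{\mathcal{O}_{\infty}}
\newcommand{\CA}{$C^*$-algebra}
\newcommand{\SCA}{$C^*$-subalgebra}

\title{Strong Pure Infiniteness of Exact $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that every exact purely infinite \CA\ is strongly purely
infinite. The same holds for every exact weakly purely infinite \CA.
This answers, for exact \CA s, a question of Kirchberg and R\o rdam.
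Nothing is assumed about the ideal structure. It follows that the
minimal tensor product of two exact \CA s is purely infinite as soon as
one of the factors is, and that a separable nuclear \CA\ absorbs
$\Oinf$ if and only if it is weakly purely infinite.
\end{abstract}

\section{Introduction}

A positive element $a$ of a \CA\ is properly infinite if
$$
a\oplus a\precsim a,
$$
where $\precsim$ denotes Cuntz subequivalence. Kirchberg and R\o rdam
used this relation in \cite{KR1} and \cite{KR2} to extend the notion of
pure infiniteness to \CA s which are not simple. They arrived at three
conditions.

\begin{df}\label{Dpi}
A \CA\ $A$ is {\em weakly purely infinite} if there is an integer
$n\ge 1$ such that $a\otimes 1_n$ is properly infinite for every
$a\in A_+.$ It is {\em purely infinite} if one can take $n=1$ (see
Theorem 4.16 of \cite{KR1}).
\end{df}

\begin{df}\label{Dspi}
A \CA\ $A$ is {\em strongly purely infinite} if, for every positive
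matrix
$\left(\begin{smallmatrix} a_1 & x^*\\ x & a_2\end{smallmatrix}\right)$
in $M_2(A)$ and every $\ep>0,$ there are $d_1,d_2\in A$ such that
$$
\|d_1^*a_1d_1-a_1\|\le\ep,\qquad \|d_2^*a_2d_2-a_2\|\le\ep,\qquad
\|d_2^*xd_1\|\le\ep.
$$
\end{df}

Strong pure infiniteness implies pure infiniteness, which implies weak
pure infiniteness. The two weaker conditions are statements about the
Cuntz semigroup, and the weakest one says precisely that the ultrapower
of $A$ is traceless (Theorem 4.8 of \cite{KR2}). The structure theory,
on the other hand, needs the strongest one. A separable nuclear \CA\ is
strongly purely infinite exactly when it absorbs $\Oinf$ tensorially, and
it is for these algebras that one has a classification by ideal-related
$KK$-theory (\cite{Ki}, \cite{Ga}). Kirchberg and R\o rdam asked whether
the three conditions are equivalent (Question 9.5 of \cite{KR2}).

They showed in \cite{KR2} that this is so for simple \CA s, for \CA s of
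real rank zero and for approximately divisible \CA s. Most later
results place a restriction on the primitive ideal space. Blanchard and
Kirchberg \cite{BK} treated the case that this space is Hausdorff, and
obtained the equivalence of all three conditions when it is also finite
dimensional. For separable \CA s of topological dimension zero the two
implications are due to Elliott and Rouzbehani \cite{ER} and to Pasnicu
and R\o rdam \cite{PR}. The recent preprint \cite{OA} derives
$\mathcal{Z}$-stability of a separable nuclear \CA\ from almost
unperforation and divisibility of its Cuntz semigroup. Together with
\cite{R2}, this gives that separable {\em nuclear} purely infinite \CA s
are strongly purely infinite. That route is closed beyond the nuclear
case, since an exact purely infinite \CA\ need not absorb $\Oinf,$ even
when it is simple (see \cite{DR}).

We answer the question for all exact \CA s.

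\begin{thm}\label{MT1}
Let $A$ be an exact \CA. The following are equivalent:
\begin{enumerate}
\item[{\rm (1)}] $A$ is weakly purely infinite;
\item[{\rm (2)}] $A$ is purely infinite;
\item[{\rm (3)}] $A$ is strongly purely infinite.
\end{enumerate}
\end{thm}

Here $A$ need not be separable or unital, and it may have no non-zero
projections. For example, a reduced crossed product of an exact \CA\ by
an exact discrete group is strongly purely infinite whenever it is weakly
purely infinite. The question remains open for \CA s which are not exact.

It was also asked in \cite{KR1} whether pure infiniteness passes to
minimal tensor products. Theorem \ref{MT1} and the known properties of
strongly purely infinite \CA s give the following.

\begin{thm}\label{MT2}
Let $A$ be an exact weakly purely infinite \CA.
\begin{enumerate}
\item[{\rm (1)}] $A\otimes_{\min}B$ is strongly purely infinite for every
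exact \CA\ $B.$ In particular, so is $C_0(X,A)$ for every locally compact
Hausdorff space $X.$
\item[{\rm (2)}] If $A$ is separable and nuclear, then
$A\cong A\otimes\Oinf.$
\end{enumerate}
\end{thm}

Both implications in Theorem \ref{MT1} meet the same difficulty. One
would like to cut a self-adjoint element $k$ at a level $\lambda,$ and to
make one construction above $\lambda$ and another one below $\lambda.$
Both constructions give nothing in a quotient in which $k$ is equal to
$\lambda$ on the hereditary \SCA\ under consideration. We show in
\ref{GP} that, in an exact \CA, a single small perturbation of $k$ rules
this out in all the relevant quotients at once, with an estimate that
depends only on the size of the perturbation. The perturbation is built
from large unitary matrices. That such matrices are almost uncorrelated
with any fixed tuple in an exact \CA\ is an idea which goes back to
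Pisier \cite{Pi} and to Haagerup and Thorbj\o rnsen, who applied it to
comparison theory in \cite{HT1}. We use it in the form provided by
\cite{HT2}. The proof of Theorem \ref{MT1} does not depend on \cite{OA}
or on any absorption theorem.

\section{Preliminaries}

\begin{NN}
Let $A$ be a \CA. We write $\tilde A$ for its minimal unitization,
$\hat A$ for its spectrum and $H_\pi$ for the Hilbert space of
$\pi\in\hat A.$ Every $\pi\in\hat A$ is extended unitally to $\tilde A.$
The closed ideal generated by $c\in A$ is denoted by $\Id(c).$ For
$d\in A_+,$ put
$$
\Her(d)=\overline{dAd}\qquad\text{and}\qquad
H_\pi(d)=\overline{\pi(d)H_\pi}.
$$
If $\pi(d)\ne0,$ then $\pi(\Her(d))$ acts irreducibly on $H_\pi(d).$
For $\ep>0,$ let $f_\ep$ be the continuous function which is $0$ on
$[0,\ep/2],$ linear on $[\ep/2,\ep]$ and $1$ on $[\ep,\infty).$ All
tensor products are minimal.
\end{NN}

\begin{NN}\label{spec}
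For $a\in A,$ the function $\pi\mapsto\|\pi(a)\|$ is lower semicontinuous
on $\hat A,$ and
$$
K(a,\ep)=\{\pi\in\hat A:\|\pi(a)\|\ge\ep\}
$$
is compact for every $\ep>0$ (3.3.2 and 3.3.7 of \cite{Dix}). Compact sets
are not assumed to be Hausdorff or closed. We use the following two
consequences freely.

(i) Let $K\subset\hat A$ be compact and let $X\subset A$ be a subset with
$\pi(X)\ne\{0\}$ for all $\pi\in K.$ Then there are $c_1,...,c_p\in X$ and
$\dt>0$ such that $\max_i\|\pi(c_i)\|>\dt$ for all $\pi\in K.$

(ii) If $a\in A_+$ and $\pi(c)\ne 0$ for all $\pi\in K(a,\ep),$ then
$(a-\ep)_+\in\Id(c).$ Indeed, every irreducible representation which
annihilates $c$ annihilates $(a-\ep)_+.$
\end{NN}

\begin{NN}\label{cuntz}
For positive matrices $a$ and $b$ over $A,$ the relation $a\precsim b$
means that $r_j^*br_j\to a$ for some rectangular matrices $r_j$ over $A.$
In that case, for every $\ep>0,$ there is $r$ with $r^*br=(a-\ep)_+$ (see
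\cite{R1}). It is convenient to count $0$ as properly infinite. If $b$ is
properly infinite, then $a\precsim b$ for every positive matrix $a$ over
the ideal generated by the entries of $b$ (Proposition 3.5 of
\cite{KR1}). If $A$ is purely infinite, then so are $M_2(A)$ and
$A\otimes\mathcal{K}$ (Theorem 4.23 of \cite{KR1}). Cuntz comparison in a
hereditary \SCA\ of $A$ agrees with that in $A.$ So weak pure
infiniteness, like exactness, passes to hereditary \SCA s.
\end{NN}

\begin{lem}\label{frame}
Let $d\in A_+$ be properly infinite, let $\ep>0$ and let $N\ge1.$ Then
there are $v_1,...,v_N\in\Her(d)$ such that
$$
v_i^*v_j=\dt_{i,j}f_\ep(d),\qquad 1\le i,j\le N.
$$
\end{lem}

\begin{proof}
Since $d\otimes 1_N\precsim d,$ there is a row $(r_1,...,r_N)$ over $A$
with $r_i^*dr_j=\dt_{i,j}(d-\ep/4)_+.$ Let
$\psi(t)=(f_\ep(t)/(t-\ep/4))^{1/2}$ for $t\ge\ep/2$ and $\psi(t)=0$
otherwise. Take $v_i=d^{1/2}r_i\psi(d).$
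\end{proof}

\begin{df}
An element $d\in A_+$ will be called {\em spectrally infinite} if
$(d-t)_+$ is properly infinite for every $t\ge0.$ In a purely infinite
\CA\ all positive elements are spectrally infinite.
\end{df}

\begin{lem}\label{cover}
Let $A$ be weakly purely infinite, let $d\in A_+$ and let
$K\subset\hat A$ be a compact set such that $\pi(d)\ne0$ for all
$\pi\in K.$ Then there are $\ep>0$ and spectrally infinite elements
$d_1,...,d_p\in\Her(d)$ such that $K\subset\bigcup_{j=1}^pK(d_j,\ep).$
\end{lem}

\begin{proof}
Let $n$ be as in \ref{Dpi} and let $\pi\in K.$ The operator
$\pi(d)\otimes 1_n$ is non-zero and properly infinite, so $H_\pi(d)$ is
infinite dimensional. We now use Glimm's argument. By Kadison's
transitivity theorem, restriction to an $n$-dimensional subspace of
$H_\pi(d)$ maps a \SCA\ of $\Her(d)$ homomorphically onto $M_n.$ The cone
$C_0((0,1])\otimes M_n$ is projective (see \cite{Lo}). So there is a
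homomorphism $\varphi: C_0((0,1])\otimes M_n\to\Her(d)$ such that
$d_\pi=\varphi(\iota\otimes1_n)$ satisfies $\pi(d_\pi)\ne0,$ where
$\iota(t)=t.$ The element $(d_\pi-t)_+$ is Cuntz equivalent to
$\varphi((\iota-t)_+\otimes e_{1,1})\otimes1_n.$ Hence $d_\pi$ is
spectrally infinite. Apply \ref{spec}(i) to $\{d_\pi:\pi\in K\}.$
\end{proof}

Let $\F_m$ be the free group on $g_1,...,g_m,$ and let $L_g$ be the left
translation by $g$ on $\ell^2(\F_m).$

\begin{thm}[Haagerup and Thorbj\o rnsen \cite{HT2}]\label{HT}
For every $m\ge2,$ there are unitaries $z_1^{(N)},...,z_m^{(N)}\in M_N,$
$N=1,2,...,$ such that $L_{g_l}\mapsto[(z_l^{(N)})_N]$ extends to a
unital embedding
$$
C_r^*(\F_m)\to\prod_NM_N\Big/\bigoplus_NM_N.
$$
\end{thm}

\section{Perturbations of self-adjoint elements}

The first lemma is well known (see \cite{HP} and \cite{HT2}). It is the
only place where exactness enters.

\begin{lem}\label{random}
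Let $A$ be an exact \CA, let $m\ge 2$ and let $x_1,...,x_m\in A$ be
contractions. Then there are $N\ge1$ and unitaries $z_1,...,z_m\in M_N$
such that
$$
\Big\|\sum_{l=1}^mx_l\otimes z_l\Big\|\le3\sqrt m.
$$
\end{lem}

\begin{proof}
Let $P_l$ and $P_l'$ be the projections of $\ell^2(\F_m)$ onto the spans
of the reduced words beginning with $g_l$ and with $g_l^{-1},$
respectively. These $2m$ projections are mutually orthogonal, and
$L_{g_l}=P_lL_{g_l}+L_{g_l}P_l'.$ Put $T_1=\sum_lx_l\otimes P_lL_{g_l}$
and $T_2=\sum_lx_l\otimes L_{g_l}P_l'.$ Then $\|T_1^*T_1\|\le m$ and
$\|T_2T_2^*\|\le m.$ Thus $\|\sum_lx_l\otimes L_{g_l}\|\le2\sqrt m.$

Since $A$ is exact,
$$
A\otimes\Big(\prod_NM_N\Big/\bigoplus_NM_N\Big)=
\Big(A\otimes\prod_NM_N\Big)\Big/\Big(A\otimes\bigoplus_NM_N\Big).
$$
So, with the unitaries of \ref{HT}, the element
$\sum_lx_l\otimes(z_l^{(N)})_N$ has distance at most $2\sqrt m$ from
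$A\otimes\bigoplus_NM_N.$ Therefore
$\limsup_N\|\sum_lx_l\otimes z_l^{(N)}\|\le2\sqrt m.$
\end{proof}

In the next theorem no relation between $k$ and $d$ is assumed. It will be
important in Section 5 that the lower bound in (\ref{GP-0}) does not depend
on $\|k\|.$

\begin{thm}\label{GP}
Let $A$ be an exact \CA, let $d\in A_+$ be spectrally infinite, let
$k\in A$ be self-adjoint and let $\ep,s>0.$ Then there is a self-adjoint
$y\in\Her(d)$ with $\|y\|\le s$ which has the following property. For
every $\pi\in K(d,\ep),$ there are unit vectors $\xi_+,\xi_-\in H_\pi(d)$
such that
\begin{equation}\label{GP-0}
\la\pi(k+y)\xi_+,\xi_+\ra-\la\pi(k+y)\xi_-,\xi_-\ra\ge s.
\end{equation}
\end{thm}

\begin{proof}
After dividing $k$ by $s,$ we may take $s=1.$ Choose $m\ge2$ with
$3\|k\|\sqrt m\le m/2.$ Put $f=f_{\ep/4}(d).$ By \ref{frame}, there are
$u_1,...,u_m,w_1,...,w_m\in\Her(d)$ such that
\begin{equation}\label{GP-1}
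u_l^*u_j=w_l^*w_j=\dt_{l,j}f\qquad\text{and}\qquad w_l^*u_j=0
\end{equation}
for all $l$ and $j.$ Put $x_l=w_l^*ku_l.$ Then $\|x_l\|\le\|k\|.$ By
\ref{random}, there are $N\ge1$ and unitaries $z_1,...,z_m\in M_N$ with
\begin{equation}\label{GP-2}
\Big\|\sum_{l=1}^mx_l\otimes z_l\Big\|\le m/2.
\end{equation}

Now that $N$ is known, we apply \ref{frame} a second time, to the properly
infinite element $d'=(d-\ep/4)_+.$ Put $f'=f_{\ep/4}(d').$ We obtain
$v_1,...,v_N\in\Her(d')$ with $v_i^*v_j=\dt_{i,j}f'.$ Note that $f$ acts
as a unit on $\Her(d').$ Define $\rho:M_N\to\Her(d')$ by
$$
\rho((\alpha_{i,j}))=\sum_{i,j=1}^N\alpha_{i,j}v_iv_j^*.
$$
The row $(v_1,...,v_N)$ is a contraction, so $\rho$ is contractive. Let
$\bar z_l$ be the entrywise complex conjugate of $z_l,$ and define
$$
y=\sum_{l=1}^m\big(w_l\rho(\bar z_l)u_l^*+u_l\rho(\bar z_l)^*w_l^*\big)
\in\Her(d).
$$
Then $y=UYU^*,$ where $U=(u_1,...,u_m,w_1,...,w_m)$ is a contractive row
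and $Y\in M_{2m}(A)$ is a self-adjoint contraction. So $\|y\|\le1.$ By
(\ref{GP-1}),
\begin{equation}\label{GP-3}
w_l^*(k+y)u_l=x_l+\rho(\bar z_l),\qquad l=1,...,m.
\end{equation}

Let $\pi\in K(d,\ep).$ Choose a unit vector $\zeta$ in the spectral
subspace of $\pi(d)$ for $(\ep/2,\infty).$ Then $\pi(f')\zeta=\zeta.$ Let
$e_1,...,e_N$ be the standard basis of $\C^N,$ and define
$J:\C^N\to H_\pi$ by $Je_i=\pi(v_i)\zeta.$ Then $J$ is an isometry,
$\pi(f)J=J,$ and $J^*\pi(\rho(z))J=z$ for all $z\in M_N.$ By
(\ref{GP-3}),
$$
t_l:=J^*\pi(w_l^*(k+y)u_l)J=J^*\pi(x_l)J+\bar z_l.
$$
Each $\bar z_l\otimes z_l$ fixes the vector $\sum_ie_i\otimes e_i,$ so
$\|\sum_l\bar z_l\otimes z_l\|=m.$ The map $x\mapsto J^*\pi(x)J$ is
completely contractive. Hence (\ref{GP-2}) gives
$$
\Big\|\sum_{l=1}^mt_l\otimes z_l\Big\|\ge m-m/2=m/2.
$$
Thus $\|t_l\|\ge1/2$ for some $l.$ Choose unit vectors
$\alpha,\beta\in\C^N$ such that $\la t_l\alpha,\beta\ra$ is real and at
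least $1/2.$ By (\ref{GP-1}), $\xi=\pi(u_l)J\alpha$ and
$\eta=\pi(w_l)J\beta$ are orthogonal unit vectors in $H_\pi(d).$ They
satisfy $\la\pi(k+y)\xi,\eta\ra\ge1/2.$ So (\ref{GP-0}) holds for
$\xi_\pm=(\xi\pm\eta)/\sqrt2.$
\end{proof}

\begin{lem}\label{GP2}
Let $A$ be an exact weakly purely infinite \CA, let $d\in A_+$ and let
$K\subset\hat A$ be a compact set such that $\pi(d)\ne0$ for all
$\pi\in K.$ Let $k\in A$ be self-adjoint and let $\dt>0.$ Then there is a
self-adjoint $y\in\Her(d)$ with $\|y\|<\dt$ such that, for every
$\pi\in K,$ the compression of $\pi(k+y)$ to $H_\pi(d)$ is not a scalar.
\end{lem}

\begin{proof}
Let $d_1,...,d_p$ and $\ep$ be given by \ref{cover}. Put $s_j=4^{-j}\dt.$
For $j=1,...,p$ in turn, apply \ref{GP} to $d_j,$
$k+y_1+\cdots+y_{j-1},$ $\ep$ and $s_j,$ and call the result $y_j.$ Put
$y=\sum_jy_j.$ Then $y\in\Her(d)$ and $\|y\|<\dt.$

Let $\pi\in K,$ say $\pi\in K(d_j,\ep).$ The unit vectors
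$\xi_\pm\in H_\pi(d_j)\subset H_\pi(d)$ provided by the $j$-th step satisfy
$$
\la\pi(k+y)\xi_+,\xi_+\ra-\la\pi(k+y)\xi_-,\xi_-\ra
\ge s_j-2\sum_{i>j}s_i\ge s_j/3>0.
$$
\end{proof}

\begin{NN}
Only the following consequence of \ref{random} was used: for every
$\dt>0,$ there is $m$ such that any contractions $x_1,...,x_m\in A$
satisfy $\|\sum_lx_l\otimes z_l\|\le\dt m$ for some unitary matrices
$z_1,...,z_m.$ This property passes to \SCA s, and our proof of Theorem
\ref{MT1} applies to every \CA\ which has it.
\end{NN}

\section{Global halving}

Kirchberg and R\o rdam showed that a weakly purely infinite \CA\ is purely
infinite if and only if it has the global Glimm property (Proposition 4.15
of \cite{KR2}). This amounts to finding almost full elements of square
zero in hereditary \SCA s. We first produce two orthogonal almost full
elements, and then an almost full element which connects them. A related
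division of the problem into two parts, in terms of the Cuntz semigroup,
was made by Thiel and Vilalta \cite{TV}.

\begin{lem}\label{H1}
Let $A$ be an exact weakly purely infinite \CA\ and let $K\subset\hat A$
be compact. Then there are $b_1,b_2\in A_+$ with $b_1b_2=0$ such that
$\pi(b_1)\ne0$ and $\pi(b_2)\ne0$ for all $\pi\in K.$
\end{lem}

\begin{proof}
By \ref{spec}(i), some $d\in A_+$ vanishes nowhere on $K.$ By \ref{GP2},
there is a self-adjoint $y\in A$ such that $\pi(y)$ is not a scalar for
any $\pi\in K.$ Put $h=y+\|y\|+1\in\tilde A,$ so that $h\ge1.$ For
$\pi\in K,$ the operator $\pi(h)$ does not commute with $\pi(A),$ because
$\pi$ is irreducible. By \ref{spec}(i), there are contractions
$c_1,...,c_p\in A$ and $\sigma>0$ such that
\begin{equation}\label{H1-1}
\max_i\|\pi([h,c_i])\|\ge4\sigma\qquad\text{for all }\pi\in K.
\end{equation}

Choose an integer $L$ with $L\sigma\ge\|h\|.$ By functional calculus, put
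$h_j=\min\{(h-j\sigma)_+,\sigma\}$ for $1\le j\le L.$ Then
$h\le\sigma+\sum_jh_j.$ The closed ideal of $\tilde A$ generated by $h_j$
has a quasicentral approximate unit (\cite{Ar}). So it contains a positive
contraction $e_j$ such that
$$
\|h_j-e_j^{1/2}h_je_j^{1/2}\|\le\sigma/L\qquad\text{and}\qquad
\|[e_j,c_i]\|\le1/L\quad\text{for all }i.
$$
In particular, $h_j\le\sigma e_j+\sigma/L.$ Define
$$
g=h-\sigma\sum_{j=1}^Le_j\in\tilde A.
$$
Then $g\le2\sigma.$

Let $\pi\in K$ and put $M=\|\pi(h)\|>0.$ If $j\sigma\ge M,$ then
$\pi(h_j)=0,$ and hence $\pi(e_j)=0.$ It follows that
$\|\sigma\sum_j\pi(e_j)\|<M.$ Therefore $\pi(g_+)\ne0.$ By (\ref{H1-1}),
$\|\pi([g,c_i])\|\ge3\sigma$ for some $i.$ If $\pi(g)$ were positive, we
would have $\|\pi(g)-\sigma\|\le\sigma,$ and so
$\|\pi([g,c_i])\|\le2\sigma.$ Therefore $\pi(g_-)\ne0$ as well.

Thus no $\pi\in K$ annihilates $g_+A_+g_+$ or $g_-A_+g_-.$ These two sets
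are closed under sums. By \ref{spec}(i), we find $b_1$ in the first and
$b_2$ in the second which vanish nowhere on $K.$
\end{proof}

\begin{lem}\label{H2}
Let $A$ be an exact weakly purely infinite \CA, let $b_1,b_2\in A_+$ and
let $K\subset\hat A$ be a compact set such that $\pi(b_1)\ne0$ and
$\pi(b_2)\ne0$ for all $\pi\in K.$ Then there is
$r\in\overline{b_1Ab_2}$ such that $\pi(r)\ne0$ for all $\pi\in K.$
\end{lem}

\begin{proof}
Put $X=\overline{b_1Ab_2}.$ By irreducibility, $\pi(X)\ne\{0\}$ for all
$\pi\in K.$ So there are $c_1,...,c_p\in X$ with no common zero in $K.$ It
suffices to show that, if $p\ge2,$ then $c_1$ and $c_2$ can be replaced by
a single element of $X.$

Choose $\dt>0$ such that $\max_i\|\pi(c_i)\|^2>2\dt$ for all $\pi\in K.$
Apply \ref{GP2} to $d=c_2c_2^*,$ the compact set $K(d,2\dt),$
$k=c_1c_1^*$ and $\dt.$ Let $y$ be the resulting element. Then
$h=k+y\in\Her(b_1),$ and so
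$$
c=(h-\dt)_+c_1+(\dt-h)_+c_2\in X.
$$
Suppose that $\pi\in K$ and $\pi(c)=0.$ The two summands have orthogonal
ranges, so both vanish under $\pi.$ A unit vector $\xi$ in the range of
$\pi((h-\dt)_+)$ would then satisfy $\pi(c_1^*)\xi=0,$ whence
$$
\dt\le\la\pi(h)\xi,\xi\ra=\la\pi(y)\xi,\xi\ra<\dt.
$$
So there is no such vector, and $\pi(h)\le\dt.$ This gives
$\|\pi(c_1)\|^2=\|\pi(k)\|<2\dt.$ It also gives
$(\dt-\pi(h))\pi(c_2)=0.$ Thus $\pi(h)$ is the scalar $\dt$ on $H_\pi(d).$
By the choice of $y,$ we have $\pi\notin K(d,2\dt),$ that is,
$\|\pi(c_2)\|^2<2\dt.$ Consequently $\pi(c_i)\ne0$ for some $i\ge3.$ So
$c,c_3,...,c_p$ have no common zero in $K.$
\end{proof}

\begin{thm}\label{WP}
Every exact weakly purely infinite \CA\ $A$ is purely infinite.
\end{thm}

\begin{proof}
We claim that, if $a\in A_+$ vanishes nowhere on a compact set
$K\subset\hat A,$ then there is $b\in A_+$ which vanishes nowhere on $K$
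and satisfies $b\oplus b\precsim a.$

Choose $\dt>0$ with $\|\pi(a)\|>\dt$ for all $\pi\in K.$ Apply \ref{H1}
and then \ref{H2} to the \CA\ $B=\Her(a)$ and the compact set
$\{\pi\in\hat B:\|\pi(a)\|\ge\dt\}.$ By \ref{spec}(ii), we obtain $r\in B$
with $r^2=0$ and $(a-\dt)_+\in\Id(r).$ Then $b=r^*r$ vanishes nowhere on
$K.$ Since $r^*r$ and $rr^*$ are orthogonal, $b\oplus b$ is Cuntz
equivalent to $r^*r+rr^*\in\Her(a).$ This proves the claim.

Now let $a\in A_+$ and $\ep>0,$ and let $n$ be as in \ref{Dpi}. Repeated
use of the claim with $K=K(a,\ep)$ gives $b\in A_+$ with
$b\otimes1_n\precsim a$ and $(a-\ep)_+\in\Id(b).$ Since $b\otimes1_n$ is
properly infinite, \ref{cuntz} shows that
$$
(a-\ep)_+\oplus(a-\ep)_+\precsim b\otimes1_n\precsim a.
$$
As $\ep$ is arbitrary, $a\oplus a\precsim a.$
\end{proof}

\section{The main results}

To diagonalize a matrix as in \ref{Dspi}, we split the entry $x$ into a
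part where it is small and a part where it is bounded below. On the second
part the off-diagonal entry can be made exactly zero. The first part is
useful only if the elements $d_i$ are bounded there, with a bound that does
not depend on the level of the cut. The first lemma below will be used to
put $x$ in a suitable position, and the second one supplies the bound.

\begin{lem}\label{weight}
Let $A$ be an exact purely infinite \CA, let $a,k\in A_+,$ let
$\ep,\mu>0$ and let $0<s<1.$ Put $d=(a-\ep)_+.$ Then there is a
self-adjoint $y\in\Her(d)$ with $\|y\|\le s$ such that $S=1+y$ has the
following property. If $\pi\in K(a,2\ep)$ and $\pi(k)\le\mu\pi(S),$ then
there is $\xi\in H_\pi(d)$ with
$$
\la\pi(S)\xi,\xi\ra=1\qquad\text{and}\qquad
\la\pi(k)\xi,\xi\ra\le\frac{\mu}{1+s}.
$$
\end{lem}

\begin{proof}
Let $y$ be given by \ref{GP} for $d,$ $-k/\mu,$ $\ep$ and $s.$ Note that
$K(d,\ep)=K(a,2\ep).$ If $\pi$ is as in the statement, then
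$\pi(S-k/\mu)\ge0.$ By (\ref{GP-0}) and since $S\le1+s,$
$$
\la\pi(S-k/\mu)\xi_+,\xi_+\ra\ge s\ge\frac{s}{1+s}\la\pi(S)\xi_+,\xi_+\ra.
$$
So a multiple of $\xi_+$ has the required properties.
\end{proof}

\begin{lem}\label{bound}
Let $A$ be a purely infinite \CA, let $a\in A_+$ be a contraction, let
$p,q\in\tilde A$ and let $\ep,c>0.$ Suppose that every $\pi\in K(a,2\ep)$
satisfies
$$
\pi(p^*ap)\ne0\qquad\text{or}\qquad\|\pi(q^*aq)\|>c.
$$
Then there are $r,t\in A$ with $\|t\|^2\le1/c$ such that
$$
(pr+qt)^*a(pr+qt)=(a-3\ep)_+.
$$
\end{lem}

\begin{proof}
The open sets
$$
\{\pi\in\hat A:\ L^2\|\pi(p^*ap)\|>c\ \text{ or }\ \|\pi(q^*aq)\|>c\},
\qquad L=1,2,...,
$$
increase and cover $K(a,2\ep).$ Fix $L$ such that the $L$-th set contains
$K(a,2\ep).$ Let $w$ be the row $(Lp,\,q)$ and put $G=w^*aw\in M_2(A)_+.$
Its diagonal entries are $L^2p^*ap$ and $q^*aq.$ So
$(\pi\otimes{\rm id}_{M_2})((G-c)_+)\ne0$ for all $\pi\in K(a,2\ep).$ By
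\ref{spec}(ii), $(a-2\ep)_+\oplus0$ lies in the ideal of $M_2(A)$
generated by $(G-c)_+.$ Since $M_2(A)$ is purely infinite, \ref{cuntz}
gives a column $R\in M_{2,1}(A)$ with
$$
R^*(G-c)_+R=(a-3\ep)_+.
$$
Let $\beta(u)=((u-c)_+/u)^{1/2}$ for $u>0$ and $\beta(0)=0.$ Put
$R'=\beta(G)R.$ Then $R'^*GR'=(a-3\ep)_+.$ Since
$\beta(u)^2\le(u-c)_+/c,$ we have $\|R'\|^2\le1/c.$ Let $r$ be $L$ times
the first entry of $R',$ and let $t$ be its second entry.
\end{proof}

\begin{thm}\label{PS}
Every exact purely infinite \CA\ $A$ is strongly purely infinite.
\end{thm}

\begin{proof}
Let
$T=\left(\begin{smallmatrix} a_1 & x^*\\ x & a_2\end{smallmatrix}\right)
\in M_2(A)_+$ and let $\ep>0.$ By scaling, we may suppose that
$\|T\|\le1.$ Then $T^2\le T,$ which gives
\begin{equation}\label{PS-1}
x^*x\le a_1\qquad\text{and}\qquad xx^*\le a_2.
\end{equation}
Put
$$
c=\ep/32,\qquad\mu=(c\ep)^2,\qquad\lambda=\tfrac{21}{22}\mu,\qquad
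b_i=(a_i-\ep)_+\quad(i=1,2).
$$

Apply \ref{weight} to $a_1$ and $x^*x,$ with $\frac{11}{10}\mu$ in place
of $\mu$ and with $s=\frac12.$ Call the result $S_1,$ and put
$x_1=xS_1^{-1/2}.$ Then apply \ref{weight} to $a_2$ and $x_1x_1^*,$ with
$\mu$ and with $s=\frac1{10}.$ Call the result $S_2.$ Thus
$S_i-1\in\Her(b_i),$ $\frac12\le S_1\le\frac32$ and
$\frac9{10}\le S_2\le\frac{11}{10}.$ Define
$$
z=S_2^{-1/2}xS_1^{-1/2}\in A,\qquad k_1=z^*z,\qquad k_2=zz^*.
$$
For $u\ge0,$ put
$$
\chi(u)=\big((1-u/\lambda)_+\big)^{1/2}\qquad\text{and}\qquad
\psi(u)=1/\max\{u,\lambda\}.
$$
By \ref{frame}, there are $v_1,v_2\in\Her((k_1-\lambda)_+)$ with
$v_i^*v_j=\dt_{i,j}f_{\mu-\lambda}((k_1-\lambda)_+).$ They satisfy
\begin{equation}\label{PS-2}
v_2^*v_1=0,\qquad\chi(k_1)v_i=0,\qquad k_1\psi(k_1)v_i=v_i.
\end{equation}
Define
\begin{align*}
p_1&=S_1^{-1/2}v_1, & q_1&=S_1^{-1/2}\chi(k_1),\\
p_2&=S_2^{-1/2}z\psi(k_1)v_2, & q_2&=S_2^{-1/2}\chi(k_2).
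\end{align*}
Since $x=S_2^{1/2}zS_1^{1/2},$ we have
\begin{equation}\label{PS-3}
xp_1=S_2^{1/2}zv_1\qquad\text{and}\qquad x^*p_2=S_1^{1/2}v_2.
\end{equation}
Using (\ref{PS-2}), (\ref{PS-3}) and $\chi(k_2)z=z\chi(k_1),$ we get
\begin{equation}\label{PS-4}
p_2^*xp_1=v_2^*v_1=0,\qquad p_2^*xq_1=v_2^*\chi(k_1)=0,\qquad
q_2^*xp_1=z\chi(k_1)v_1=0
\end{equation}
and
\begin{equation}\label{PS-5}
\|q_2^*xq_1\|=\|z\chi(k_1)^2\|\le\lambda^{1/2}\le c\ep.
\end{equation}

Let $i\in\{1,2\}$ and $\pi\in K(a_i,2\ep).$ We claim that
\begin{equation}\label{PS-6}
\pi(p_i^*a_ip_i)\ne0\qquad\text{or}\qquad\|\pi(q_i^*a_iq_i)\|>c.
\end{equation}

Suppose first that $\|\pi(z)\|^2>\mu.$ Then $\pi(v_1)\ne0$ and
$\pi(v_2)\ne0.$ Since $v_1=\psi(k_1)z^*zv_1,$ also $\pi(zv_1)\ne0.$ By
(\ref{PS-3}), $\pi(xp_1)\ne0$ and $\pi(x^*p_2)\ne0.$ By (\ref{PS-1}),
$\pi(p_i^*a_ip_i)\ne0.$

Suppose next that $\|\pi(z)\|^2\le\mu.$ Until the claim is proved, we write
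$b$ for $\pi(b)$ when $b\in\tilde A.$ We first find $\xi\in H_\pi(b_i)$ such
that $\theta=S_i^{1/2}\xi$ is a unit vector with
\begin{equation}\label{PS-7}
\la k_i\theta,\theta\ra\le\tfrac{10}{11}\mu.
\end{equation}
Let $i=2.$ The inequality $k_2\le\mu$ says that $x_1x_1^*\le\mu S_2.$ The
vector $\xi$ given by \ref{weight} satisfies
$\la k_2\theta,\theta\ra=\la x_1x_1^*\xi,\xi\ra\le\frac{10}{11}\mu.$
Let $i=1.$ From $x_1=S_2^{1/2}z$ we get $x_1^*x_1\le\frac{11}{10}\mu,$ that
is, $x^*x\le\frac{11}{10}\mu S_1.$ The vector $\xi$ given by \ref{weight}
satisfies $\|x\xi\|^2\le\frac23\cdot\frac{11}{10}\mu.$ Hence
$$
\la k_1\theta,\theta\ra=\|S_2^{-1/2}x\xi\|^2
\le\tfrac{10}{9}\cdot\tfrac23\cdot\tfrac{11}{10}\mu
=\tfrac{22}{27}\mu\le\tfrac{10}{11}\mu.
$$
So (\ref{PS-7}) holds in both cases. Since $\chi(u)^2\ge1-u/\lambda,$ it
implies that
$$
\|\chi(k_i)\theta\|^2\ge1-\tfrac{10}{11}\cdot\tfrac{22}{21}=\tfrac1{21}.
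$$
Because $S_i-1\in\Her(b_i),$ the vector $S_i\xi$ lies in $H_\pi(b_i),$
which is the spectral subspace of $a_i$ for $(\ep,\infty).$ So
$S_i\xi=a_i^{1/2}\zeta$ for a vector $\zeta$ with
$$
\|\zeta\|^2\le\|S_i\xi\|^2/\ep=\|S_i^{1/2}\theta\|^2/\ep\le3/(2\ep).
$$
Moreover,
$q_i^*a_i^{1/2}\zeta=\chi(k_i)S_i^{-1/2}S_i\xi=\chi(k_i)\theta.$ Therefore
$$
\|q_i^*a_iq_i\|=\|q_i^*a_i^{1/2}\|^2\ge\frac1{21}\cdot\frac{2\ep}{3}>c.
$$
This proves the claim (\ref{PS-6}).

By \ref{bound}, there are $r_i,t_i\in A$ with $\|t_i\|^2\le1/c$ such that
$d_i=p_ir_i+q_it_i\in A$ satisfies $d_i^*a_id_i=(a_i-3\ep)_+.$ In
particular,
$$
\|d_i^*a_id_i-a_i\|\le3\ep,\qquad i=1,2.
$$
By (\ref{PS-4}) and (\ref{PS-5}),
$$
\|d_2^*xd_1\|=\|t_2^*q_2^*xq_1t_1\|\le\ep.
$$
Since $\ep$ is arbitrary, $A$ is strongly purely infinite.
\end{proof}

\begin{NN} Proof of Theorem \ref{MT1}. \end{NN}
\begin{proof}
The implication (1) $\Rightarrow$ (2) is \ref{WP}, and (2) $\Rightarrow$ (3)
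is \ref{PS}. The implications (3) $\Rightarrow$ (2) $\Rightarrow$ (1) hold
for all \CA s (Proposition 5.4 of \cite{KR2}).
\end{proof}

\begin{NN} Proof of Theorem \ref{MT2}. \end{NN}
\begin{proof}
By \ref{MT1}, $A$ is strongly purely infinite. Kirchberg and Sierakowski
\cite{KS} proved that the minimal tensor product of a strongly purely
infinite \CA\ and an exact \CA\ is strongly purely infinite. This gives (1).

If $A$ is separable and nuclear, then $A\otimes\mathcal{K}$ is separable,
nuclear and stable, and it is strongly purely infinite by \ref{cuntz} and
\ref{MT1}. Such a \CA\ absorbs $\Oinf,$ by Theorem 8.6 of \cite{KR2}. For
separable \CA s, absorption of $\Oinf$ passes to hereditary \SCA s (see
Section 3 of \cite{TW}). Hence $A\cong A\otimes\Oinf.$
\end{proof}

\end{document}
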